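\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Morse index, size and number of molecular equilibria]{Morse index, size and number of molecular equilibria in quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Born--Oppenheimer energy of an arbitrary neutral or positively charged molecule, of total nuclear charge $|Z|$, in which every nucleus is free to move. We prove that a critical point made of $K$ fragments at mutual distances larger than $C|Z|^5$ has Morse index at least $K-1$, where $C$ is universal. Nothing is assumed about the shapes, charges, multipoles or ground state multiplicities of the fragments. It follows that a transition state has at most two fragments, that every stable configuration has diameter at most $C|Z|^6$, and that a molecule has only finitely many isomers. We also bound the ionization and dissociation energies from below by inverse powers of $|Z|$. This makes the binding theorem of Lieb and Thirring effective, and shows that every neutral system with quantum nuclei has a ground state once the nuclear masses exceed a fixed power of $|Z|$. The proof rests on a quaternionic extension of Earnshaw's theorem and on a lower bound for the response of the electrons.
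\end{abstract}

\tableofcontents

Chemistry describes a molecule through the critical points of its ground state energy, seen as a function of the positions of the nuclei. Local minima are isomers, and saddle points of index one are transition states. It is taken for granted that the isomers are finite in number and that none of these configurations is a loose cloud of distant pieces. This is not obvious from Schr\"odinger's equation. The configuration space is unbounded, and distant pieces exert on each other forces of both signs which could balance.

The basic rigorous result is due to Lieb and Thirring~\cite{LT}. Together with the work of Morgan and Simon~\cite{MS}, it shows that the energy of a neutral molecule attains its infimum. The argument compares energies, so it says nothing about the other critical points. It also relies on compactness, so it gives no bound on the size or on the binding energy of the minimizer. Stability of matter bounds the size from below~\cite{Li}. We know of no explicit bound from above for a general molecule.

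Lewin~\cite{Le1,Le2} began the study of saddle points and showed that the decisive quantity is the Morse index of configurations in which the molecule has split. Anapolitanos and Lewin~\cite{AL} estimated this index for two rigid sub-molecules, through a case by case analysis of their multipolar interactions, under non-degeneracy assumptions. Some of these assumptions were relaxed by Anapolitanos, Olivieri and Zalczer~\cite{AOZ}, who point out that the restriction to two rigid pieces has no physical justification and seems very hard to remove.

In this paper we bound the Morse index for any number of fragments, flexible or not, and with constants polynomial in the size of the system. Each large gap in a critical configuration produces one unstable direction. The proof uses no expansion in the distance, which is why no hypothesis on the fragments is needed. From it we deduce the finiteness of the number of isomers and explicit bounds on their size and stability.

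The results are stated in the next section, together with their limitations and an outline of the method. The remaining sections contain the proofs.

\section{Model and main results}

\subsection{Equilibria and their Morse index}

\subsubsection{The Hamiltonian}
We use the setting of~\cite{AL}. There are $M$ nuclei with positive integer charges $Z=(z_1,\dots,z_M)$ at distinct points $Y=(y_1,\dots,y_M)$ of $\R^3$, and $|Z|=\sum_m z_m$. The Hamiltonian of $N$ electrons is
\[
H_N(Y)=\sum_{j=1}^N\Big(-\Delta_{x_j}-\sum_{m=1}^M\frac{z_m}{|x_j-y_m|}\Big)+\sum_{j<k}\frac1{|x_j-x_k|}+W(Y),
\]
where $W(Y)=\sum_{m<l}z_mz_l|y_m-y_l|^{-1}$. It acts on antisymmetric functions with spin, and
\[
\boxed{E_N(Y):=\min\sigma\big(H_N(Y)\big).}
\]
The essential spectrum starts at $E_{N-1}(Y)$, and $E_N(Y)$ lies strictly below it when $N\le|Z|$ \cite{Zh,RS}. We write $|\Psi|^2$ for the density on $\R^{3N}$, summed over spins. The letters $c,C,C_0,C_1,\dots$ denote positive universal constants.

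Since $E_N$ need not be differentiable, we use the notion of critical point of~\cite{Le1,AL}.

\begin{definition}[Equilibrium and Morse index]
A configuration $Y$ is an \emph{equilibrium} if $H_N(Y)$ has a normalized ground state $\Psi$ such that $Y'\mapsto\ps{\Psi,H_N(Y')\Psi}$ has zero gradient at $Y$. Its \emph{Morse index} is the largest dimension of a subspace of $\R^{3M}$ on which
\[
E_N(Y+v)\le E_N(Y)-\varepsilon|v|^2
\]
for some $\varepsilon>0$ and all small $v$.
\end{definition}

Where $E_N$ is $C^2$, the index is the number of negative eigenvalues of the Hessian. A local minimum which has a ground state is an equilibrium of index zero.

\subsubsection{A lower bound on the index}
For $G>0$, join two nuclei when their distance is at most $G$. We call the connected components of this graph the \emph{$G$-fragments} of $Y$. Each has diameter at most $MG$. Our main result is the following.

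\begin{theorem}[Morse index of a fragmented equilibrium]\label{thm:index}
There is a universal constant $C_0$ with the following property. Let $1\le N\le|Z|$ and $G=C_0|Z|^5$. If an equilibrium has $K$ $G$-fragments, then
\[
\boxed{\text{its Morse index is at least } K-1.}
\]
\end{theorem}

The distances between the fragments are arbitrary and may be of completely different orders. They need not be large compared with the diameters of the fragments.

In particular, an equilibrium of index one consists of at most two fragments, each of diameter at most $C_0|Z|^6$. So transition states of any molecule can only run off to infinity by splitting into two bounded pieces, which is the geometry considered in~\cite{Le1,AL,AOZ}.

\subsection{Isomers}
We call \emph{isomer} a connected component of the set of local minima of $E_N$. This identifies configurations related by a rigid motion, and it allows for degenerate minima.

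\begin{theorem}[Size and number of isomers]\label{thm:isomers}
Let $1\le N\le|Z|$.
\begin{itemize}
\item[(i)] Every local minimum of $E_N$ satisfies, for $m\neq l$,
\[
\boxed{\frac1{2|Z|^2}\le|y_m-y_l|\le C_0M|Z|^5.}
\]
\item[(ii)] There are finitely many isomers, and $E_N$ is constant on each of them.
\item[(iii)] Let $0<\delta\le1$. Consider a family of local minima such that every path between two of them, $Y$ and $Y'$, reaches the level $\max\{E_N(Y),E_N(Y')\}+\delta$. This family has at most $(C|Z|^{12}/\delta)^{3M}$ elements.
\end{itemize}
\end{theorem}

No bound on the energy is assumed, so the theorem includes metastable states lying above a dissociation threshold.

\subsection{Effective binding}

\subsubsection{Ionization}
The proof of Theorem~\ref{thm:index} needs a quantitative form of Zhislin's theorem which does not deteriorate when the nuclei spread out.

\begin{theorem}[Ionization energy]\label{thm:ion}
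For $1\le N\le|Z|$ and every $Y$,
\[
E_{N-1}(Y)-E_N(Y)\ge\frac1{5400\,M^2|Z|^{4/3}}.
\]
\end{theorem}

For a neutral atom, the recent preprint~\cite{OA} gives a lower bound independent of $|Z|$. What matters here is the uniformity in $Y$.

\subsubsection{Dissociation and quantum nuclei}
A \emph{subsystem} $A$ consists of some of the nuclei and of a number $N_A\geq0$ of electrons. Let $e(A)$ be the infimum of its ground state energy over the positions of its nuclei, with $e(A)=0$ if it has none. The dissociation threshold $\Sigma$ is the minimum of $e(A)+e(B)$ over all splittings of the molecule into two non-empty subsystems, neutral or not.

\begin{theorem}[Effective binding of neutral molecules]\label{thm:bind}
Let $N=|Z|$.
\begin{itemize}
\item[(i)] We have $\min_YE_N(Y)\le\Sigma-c|Z|^{-43}$.
\item[(ii)] Give the nuclei masses $\mu_m\ge C|Z|^{138}$, and let identical nuclei be bosons or fermions. After removal of the center of mass, the operator $-\sum_m(2\mu_m)^{-1}\Delta_{y_m}+H_N(Y)$ has a ground state, at least $c|Z|^{-43}$ below its essential spectrum.
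\end{itemize}
\end{theorem}

The strict inequality in (i) is the theorem of Lieb and Thirring~\cite{LT}. It implies binding for sufficiently heavy nuclei, but does not say how heavy. Explicit results with finite masses concern small systems, such as the hydrogen molecule~\cite{RFGS}. By (ii), all neutral molecules are bound up to a size which grows like a power of the nuclear mass.

\subsubsection{What is not proved}
Our exponents are far from the expected ones. For bounded charges, a global minimizer should have diameter of order $M^{1/3}$, and the bounds in Theorem~\ref{thm:bind} should not depend on $M$. Also, Theorem~\ref{thm:index} allows an index one equilibrium with two distant fragments. It therefore does not imply the compactness of min-maxing paths conjectured in~\cite{Le1,AL}, about which we make no claim.

\subsection{Sketch of the proof of Theorem~\ref{thm:index}}

\subsubsection*{\bf Step 1. The classical energy}
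We translate the fragments independently and carry the electrons along by Hunziker's distortion~\cite{Hu}. The Hessian of the Coulomb energy is then made of $3\times3$ blocks which are symmetric and traceless. For two fragments this gives one non-positive direction, which is Earnshaw's theorem~\cite{Ea}. For $K$ fragments we get $K-1$ such directions by using quaternions. The argument is modelled on that of Andreotti and Frankel~\cite{AF} in the complex case; quaternionic Hessians are studied in~\cite{Al}.

\subsubsection*{\bf Step 2. The cost of the distortion}
The kinetic energy only changes in the empty regions between the fragments. By Theorem~\ref{thm:ion} this change is exponentially small.

\subsubsection*{\bf Step 3. The response of the electrons}
If the force between fragments depends on the positions of the electrons, then the electrons can rearrange and lower the energy. This is the mechanism of the van der Waals attraction~\cite{LT,AS}. In the physics literature it has been used to extend Earnshaw's theorem to Casimir forces~\cite{RKE}. Here the contributions of different particles can cancel to high order, and we have no expansion at our disposal. An argument in the spirit of Tur\'an's power sum method~\cite{Tu} shows that the gain across a gap of width $r$ is still at least $r^{-C|Z|}$. This is enough to beat the error of Step~2.

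\section{Proof of Theorem~\ref{thm:ion}: the ionization energy}

We will often use that, for an eigenfunction $H\Psi=E\Psi$ and a bounded real Lipschitz function $g$, symmetric or not,
\begin{equation}\label{eq:ims}
\ps{g\Psi,(H-E)g\Psi}=\int|\nabla g|^2|\Psi|^2.
\end{equation}
The identity also holds for Dirichlet eigenfunctions.

Zhislin's proof adds an electron on a large sphere around the molecule. We add it instead according to the equilibrium measure of a neighborhood of the nuclei, whose capacity is bounded independently of $Y$.

Let $g=900M|Z|^{4/3}$ and $s=g|Z|^{-2/3}/3$. Let $\mu$ be the equilibrium measure of $\bigcup_m\overline B(y_m,3g)$, see~\cite{La}. It lives on the boundary of this set. Its potential is at most $1$ everywhere and equals $1$ at each $y_m$. Its mass $Q$ satisfies $3g\le Q\le3Mg$, by monotonicity and subadditivity of the capacity.

Let $\sigma$ be the convolution of $\mu/Q$ with the uniform probability measure on $B(0,g)$. It is supported at distance at least $2g$ from the nuclei. By Newton's theorem, its potential is at most $1/Q$, with equality at the nuclei. The bound on the potential of $\mu$ gives $\mu(B(x,g))\le g$, so the density of $\sigma$ is at most $1/(4g^2Q)$. Hence, for all $x_1,\dots,x_{N-1}$,
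\begin{equation}\label{eq:theta}
\sum_j\sigma\big(B(x_j,2s)\big)\le\frac{9Ns^3}{g^2Q}\le\frac g{3|Z|Q}\le1.
\end{equation}

Let $\Phi$ be a ground state of $H_{N-1}(Y)$. For $a\in\operatorname{supp}\sigma$, put $F_a=\prod_j\eta(|x_j-a|/s)$, where $\eta$ is $0$ on $[0,1]$, affine on $[1,2]$ and $1$ afterwards. We add to $F_a\Phi$ one electron in the Dirichlet ground state of $B(a,s)$. The other electrons avoid this ball, so antisymmetrization does not change the energy. By~\eqref{eq:ims} and Newton's theorem,
\begin{equation}\label{eq:add}
(E_N-E_{N-1})\|F_a\Phi\|^2\le\int\Big(|\nabla F_a|^2+\frac{\pi^2}{s^2}+F_a^2\,\phi(a)\Big)|\Phi|^2,
\end{equation}
where $\phi(a)=\sum_j|a-x_j|^{-1}-\sum_mz_m|a-y_m|^{-1}$.

We integrate in $a$ against $\sigma$, for fixed $x_1,\dots,x_{N-1}$. We have $\int\phi\,d\sigma\le(N-1-|Z|)/Q\le-1/Q$, and $\phi\ge-|Z|/(2g)$ on $\operatorname{supp}\sigma$. Thus~\eqref{eq:theta} gives
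\[
\int F_a^2\phi\,d\sigma\le-\frac1Q+\frac1{6Q},\qquad
\int\Big(|\nabla F_a|^2+\frac{\pi^2}{s^2}\Big)d\sigma\le\frac{11}{s^2}\le\frac1{3Q}.
\]
The average of the right side of~\eqref{eq:add} is therefore at most $-1/(2Q)$. Since $\|F_a\Phi\|\le1$, we get $E_{N-1}-E_N\ge1/(2Q)\ge1/(6Mg)$.\qed

\section{Proof of Theorem~\ref{thm:index}: the Morse index}

For later use we allow negative ions. Throughout this section $N\ge1$, $n$ is an integer with $n\ge\max(N,|Z|)$, and we assume that
\begin{equation}\label{eq:A}
E_{N-1}(Y)-E_N(Y)\ge\gamma:=\frac1{5400\,n^4}.
\end{equation}
By Theorem~\ref{thm:ion}, this holds whenever $N\le|Z|$. So Theorem~\ref{thm:index} is a special case of the following.

\begin{proposition}\label{prop:index}
Let $G=C_0n^5$. An equilibrium which satisfies~\eqref{eq:A} and has $K$ $G$-fragments has Morse index at least $K-1$.
\end{proposition}

We write $H=H_N(Y)$ and $E=E_N(Y)$, and $\Psi$ is the ground state in the definition of an equilibrium. The constant $C_0$ is chosen last, larger than required by finitely many inequalities below.

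\subsection{A priori estimates}
The hydrogen bound gives $\sum_mz_m|x-y_m|^{-1}\le\frac12(-\Delta+|Z|^2)$. Moreover $E\le W(Y)$. Hence every $\psi\in H^1$, antisymmetric or not, satisfies
\begin{equation}\label{eq:kin}
\|\nabla\psi\|^2\le Nn^2\|\psi\|^2+2\ps{\psi,(H-E)\psi}.
\end{equation}
In particular $\|\nabla\Psi\|^2\le n^3$. By Hardy's inequality, the electronic part $H^{\rm el}=H_N-W$ obeys
\begin{equation}\label{eq:lip}
\big|\ps{\psi,(H^{\rm el}(Y')-H^{\rm el}(Y))\psi}\big|\le4n\|\nabla\psi\|^2\max_m|y_m'-y_m|.
\end{equation}

Let $d(x)=\min_m|x-y_m|$, $d_0=2n/\gamma$ and $\beta=\sqrt{\gamma/32}$. Note that $d_0=Cn^5$ and $\beta=cn^{-2}$. The next lemma is a weighted Agmon estimate~\cite{Ag}. It holds for every ground state, whether or not $Y$ is an equilibrium.

\begin{lemma}[Exponential localization]\label{lem:decay}
Let $\chi>0$ be a bounded symmetric function on $\R^{3N}$ with $|\nabla\chi|\le\beta\chi$ and $\|\chi\Psi\|=1$. Then $\|\nabla(\chi\Psi)\|^2\le3n^3$ and, for $t\ge2d_0$,
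\[
\int_{\{\max_jd(x_j)\ge t\}}\big(|\chi\Psi|^2+|\nabla(\chi\Psi)|^2\big)\le Cn^4e^{-\beta t}.
\]
\end{lemma}

\begin{proof}
The first bound follows from~\eqref{eq:ims} and~\eqref{eq:kin}. On functions antisymmetric in the last $N-1$ variables and supported in $\{d(x_1)\ge d_0\}$, we have $H\ge E_{N-1}-n/d_0\ge E+\gamma/2$.

Let $F=\min\{(e^{\beta(d(x_1)-d_0)}-1)_+,L\}$ and $g=F\chi$. Then $|\nabla g|\le2\beta(F+1)\chi$, and~\eqref{eq:ims} gives
\[
\frac\gamma2\|g\Psi\|^2\le\int|\nabla g|^2|\Psi|^2\le\frac\gamma4\big(\|g\Psi\|^2+1\big).
\]
So $\|g\Psi\|\le1$. By~\eqref{eq:kin}, $\|\nabla(g\Psi)\|^2\le3n^3$, and hence $\|F\nabla(\chi\Psi)\|^2\le Cn^3$. Now let $L\to\infty$. On $\{d(x_1)\ge t\}$ we have $F^2\ge ce^{\beta t}$. Summing over the electrons gives the claim.
\end{proof}

At an equilibrium, the repulsion between the nuclei has to be balanced by the electrons. This forces some electron to come near every nucleus.

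\begin{lemma}[Balance of forces]\label{lem:force}
Let $Y$ be an equilibrium.
\begin{itemize}
\item[(i)] Any two nuclei are at distance at least $1/(2n^2)$.
\item[(ii)] Let $y,y'$ be two nuclei at distance $r\ge G$. Let $\cA\subset\R^{3N}$ be the set where $d(x_j)\le G/10$ for all $j$, no electron is within $2/r$ of $y$ or $y'$, and some electron is within $r^4$ of $y$. Then $\int_\cA|\Psi|^2\ge r^{-4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho$ be the electronic density of $\Psi$. For any vector field $X$ on $\R^3$, the equilibrium condition gives
\begin{equation}\label{eq:bal}
\sum_{m<l}z_mz_l\frac{(X(y_m)-X(y_l))\cdot(y_m-y_l)}{|y_m-y_l|^3}\le\sum_mz_m|X(y_m)|\int\frac{\rho(x)\,dx}{|x-y_m|^2}.
\end{equation}
Let $y,y'$ be any two nuclei and $X_0(x)=(x-y)/|x-y|$, with $X_0(y)=0$. This field is a subgradient of a convex function. So for $X=X_0$ every term on the left is non-negative, and the pair $(y,y')$ contributes at least $|y-y'|^{-2}$. By Hardy's inequality the right side is at most $4n^4$. This proves (i), and it shows that $W(Y)\le n^4$.

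For (ii), put $R=r^3$ and $X=\eta X_0$, where the cut-off $\eta$ equals $1$ on $B(y,R/4)$ and vanishes outside $B(y,R/2)$. The field $X-X_0$ has Lipschitz constant $C/R$. Hence the left side of~\eqref{eq:bal} is at least $r^{-2}-Cn^4/R\ge r^{-2}/2$.

Let $\chi^2=\sum_je^{-2|x_j-y|/R}$, so that $|\nabla\chi|\le\chi/R\le\beta\chi$. On the right side of~\eqref{eq:bal}, the electrons outside $B(y,R)$ contribute at most $4n^2/R^2$. By Hardy's inequality and Lemma~\ref{lem:decay}, the others contribute at most $Cn\|\nabla(\chi\Psi)\|^2\le Cn^4\|\chi\Psi\|^2$. We conclude that $\|\chi\Psi\|^2\ge r^{-3}$.

Consider the probability measure $|\chi\Psi|^2/\|\chi\Psi\|^2$. The three conditions defining $\cA$ fail with probabilities at most
\[
Cn^4e^{-\beta G/10},\qquad Cn^3r^{-2},\qquad nr^3e^{-2r},
\]
by Lemma~\ref{lem:decay}, Hardy's inequality and the definition of $\chi$, respectively. So $\cA$ has probability at least $1/2$. As $\chi^2\le n$, this gives $\int_\cA|\Psi|^2\ge r^{-3}/(2n)\geq r^{-4}$.
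\end{proof}

\subsection{Two lemmas on the Coulomb potential}

\begin{lemma}[Earnshaw's theorem for several bodies]\label{lem:quat}
Let $h(\xi)=\sum_{a,b=1}^p\xi_a\cdot B_{ab}\xi_b$ be a quadratic form on $(\R^3)^p$, where each $B_{ab}$ is a real symmetric traceless $3\times3$ matrix. Then $h\le0$ on a subspace of dimension $p$.
\end{lemma}

\begin{proof}
Let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the imaginary units of the quaternions $\mathbb H$. For $q\in\mathbb H^p$, set $u_{a\mu}=\mathbf i_\mu q_a$. The four real components of $u$ are vectors $\xi^0,\dots,\xi^3$ of $(\R^3)^p$. For a symmetric matrix $B$ we have $\sum_{\mu,\mu'}B^{\mu\mu'}\overline{\mathbf i_\mu}\,\mathbf i_{\mu'}=\operatorname{Tr}B$. Therefore
\[
\sum_{\alpha=0}^3h(\xi^\alpha)=\operatorname{Re}\sum_{a,b}\overline{q_a}\,(\operatorname{Tr}B_{ab})\,q_b=0.
\]
Suppose that $h$ has only $k<p$ non-positive eigenvalues. Asking all the $\xi^\alpha$ to be orthogonal to the corresponding eigenvectors imposes $4k$ real linear conditions on $q\in\R^{4p}$. They have a solution $q\ne0$, and for it the above sum is positive. This is a contradiction.
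\end{proof}

The next lemma says that a dipole cannot be screened to high order by a limited number of other dipoles, however strong these are.

\begin{lemma}[Dipoles cannot cancel]\label{lem:dip}
Let $J<2n$, $R\ge2n$, and
\[
g(x)=\sum_{j=0}^Jb_j\cdot\nabla_w\frac1{|x-w|}\Big|_{w=w_j},\qquad b_j\in\R^3,\quad|b_0|\ge\frac12.
\]
Assume that $|w_j|\ge1$ for all $j$, that $|w_0|\le R$, and that $|w_j-w_0|\ge1/R$ for $j\ge1$. Then $|\partial^\alpha g(0)|\ge R^{-Cn}$ for some multi-index with $1\le|\alpha|\le4n$.
\end{lemma}

\begin{proof}
Let $v(w)=w/|w|^2$, $v_j=v(w_j)$ and $b'=Dv(w_0)b_0$. We have
\[
|b'|=\frac{|b_0|}{|w_0|^2},\qquad|v_j-v_0|=\frac{|w_j-w_0|}{|w_j||w_0|}.
\]
So the vectors $v_0$, $b'$ and $v_j-v_0$ ($j\ge1$) all have length at least $1/(2R^3)$. There are at most $2n+1$ of them. Comparing areas on the sphere, we find a line making an angle at least $1/(2n)$ with each. Let $\zeta=u+iu'$, where $u,u'$ is an orthonormal basis of the plane orthogonal to this line. Then $|\zeta\cdot v|\ge1/(8nR^3)$ for each of our vectors $v$.

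Put $\lambda(w)=\zeta\cdot v(w)$ and $\lambda_j=\lambda(w_j)$, so that $|\lambda_j|\le1$. Since $\zeta\cdot\zeta=0$,
\[
(\zeta\cdot\nabla_x)^k\frac1{|x-w|}\Big|_{x=0}=(2k-1)!!\,\frac{\lambda(w)^k}{|w|}.
\]
Write $P(\lambda)=\lambda(\lambda-\lambda_0)\prod_{j\ge1}(\lambda-\lambda_j)^2=\sum_{k=1}^{4n}p_k\lambda^k$, where $\sum_k|p_k|\le2^{4n}$. Then
\[
\sum_kp_k\frac{(\zeta\cdot\nabla)^kg(0)}{(2k-1)!!}=\sum_jb_j\cdot\nabla_w\frac{P(\lambda(w))}{|w|}\Big|_{w=w_j}=\frac{P'(\lambda_0)\,\zeta\cdot b'}{|w_0|}.
\]
The right side has modulus at least $R^{-1}(8nR^3)^{-4n}$. It remains to note that $|(\zeta\cdot\nabla)^kg|\le3^k\max_{|\alpha|=k}|\partial^\alpha g|$.
\end{proof}

\subsection{Moving the fragments}\label{sec:move}
Assume $K\ge2$. Consider the complete graph on the fragments, weighted by their distances, and take a minimal spanning tree. It has $K-1$ edges $a$, of lengths $r_a>G$. Removing the edge $a$ splits the nuclei into two sets $P_a$ and $P_a^c$. By minimality of the tree, $\dist(P_a,P_a^c)=r_a$.

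Choose a smooth function $\theta_a$ on $\R^3$ which equals $1$ within $r_a/3$ of $P_a$ and vanishes beyond distance $2r_a/3$, with first and second derivatives bounded by $C$. On the support $S_a$ of $\nabla\theta_a$ we have $d(x)\ge r_a/3$. For $\xi\in(\R^3)^{K-1}$, set
\[
u_\xi(x)=\sum_a\theta_a(x)\xi_a,\qquad\varphi_\xi(x)=x+u_\xi(x),\qquad Y_\xi=(\varphi_\xi(y_m))_m.
\]
Each fragment is translated rigidly. If $y,y'$ are nuclei in the two fragments joined by $a$, then $u_\xi(y)-u_\xi(y')=\pm\xi_a$. In particular $\xi\mapsto Y_\xi-Y$ is linear and injective.

For small $\xi$, let $T_\xi$ be the unitary operator which transports every electron by the diffeomorphism $\varphi_\xi$. With $J=\det D\varphi_\xi$, the form $q_\xi(\psi)=\ps{T_\xi\psi,H_N(Y_\xi)T_\xi\psi}$ equals
\begin{equation}\label{eq:form}
\sum_j\int\Big|D\varphi_\xi(x_j)^{-T}\Big(\nabla_j\psi-\frac{\nabla J}{2J}(x_j)\,\psi\Big)\Big|^2+\int\cV_\xi|\psi|^2.
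\end{equation}
Here
\begin{equation}\label{eq:V}
\cV_\xi=\sum_{\{p,p'\}}\frac{z_pz_{p'}}{\big|p-p'+\sum_a(\theta_a(p)-\theta_a(p'))\xi_a\big|},
\end{equation}
where the sum runs over all pairs of particles, and $z_p=-1$ for an electron. Since $\theta_a$ is Lipschitz, each term is $|p-p'|^{-1}$ times a function which is holomorphic and bounded for small complex $\xi$, uniformly in $p,p'$. So $q_\xi$ is analytic in $\xi$ as a form on $H^1$.

The expansion of $q_\xi(\Psi)$ has no linear term. Indeed $\|T_\xi\Psi-\Psi\|_{H^1}=O(|\xi|)$ because $\Psi\in H^2$. The eigenvalue equation and~\eqref{eq:lip} then give $q_\xi(\Psi)=\ps{\Psi,H_N(Y_\xi)\Psi}+O(|\xi|^2)$, and $Y$ is an equilibrium. Thus
\[
q_\xi(\Psi)=E+h_{\rm kin}(\xi)+h_{\rm pot}(\xi)+O(|\xi|^3),
\]
where the two quadratic forms come from the two parts of~\eqref{eq:form}.

By~\eqref{eq:V}, the $(a,b)$ block of $h_{\rm pot}$ is an integral of scalar multiples of the Hessian of $|x|^{-1}$. It is therefore symmetric and traceless. Lemma~\ref{lem:quat} gives a subspace $\mathcal S$ such that
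\begin{equation}\label{eq:S}
\dim\mathcal S=K-1,\qquad h_{\rm pot}\le0\ \text{ on }\mathcal S.
\end{equation}
The $j$th kinetic term depends on $\xi_a$ only where $x_j\in S_a$. By Lemma~\ref{lem:decay} with $\chi=1$,
\begin{equation}\label{eq:hkin}
|h_{\rm kin}(\xi)|\le Cn^6\sum_a|\xi_a|^2e^{-\beta r_a/3}.
\end{equation}

Let $\Omega=\{\max_jd(x_j)<G/8\}$. In $\Omega$ every electron belongs to one fragment and moves with it. There the function
\[
\cF_\xi:=\frac{d}{dt}\cV_{t\xi}\Big|_{t=0}
\]
is smooth and symmetric, since it only involves pairs of particles in different fragments. We call \emph{admissible} a real symmetric Lipschitz function with compact support in $\Omega$.

\begin{proposition}[Response of the electrons]\label{prop:resp}
For every $\xi\ne0$ there is an admissible function $f$ such that
\begin{equation}\label{eq:resp}
h_{\rm kin}(\xi)+2\int f\cF_\xi|\Psi|^2+\int|\nabla f|^2|\Psi|^2<0.
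\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:index}, assuming Proposition~\ref{prop:resp}]
Let $\xi\in\mathcal S$ be a unit vector, and let $f$ satisfy~\eqref{eq:resp}. We use the trial state $\psi_t=(1+tf)\Psi$. On the support of $f$, the kinetic part of~\eqref{eq:form} does not depend on $\xi$. Together with~\eqref{eq:ims}, this gives
\begin{multline*}
q_{t\xi}(\psi_t)-E\|\psi_t\|^2\\
=t^2\Big(h_{\rm pot}(\xi)+h_{\rm kin}(\xi)+2\int f\cF_\xi|\Psi|^2+\int|\nabla f|^2|\Psi|^2\Big)+O(|t|^3).
\end{multline*}
The bracket is negative by~\eqref{eq:S} and~\eqref{eq:resp}. The same $f$ works in a neighborhood of $\xi$. By compactness of the unit sphere, $E_N(Y_\xi)\le E-\varepsilon|\xi|^2$ for all small $\xi\in\mathcal S$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:resp}}
The gaps $r_a$ may be of very different sizes, and we first select the one which dominates. Let $\nu=C_2n$, where the integer $C_2\geq4$ is fixed in Step~3. Choose an edge $a$ which maximizes $|\xi_a|r_a^{-\nu}$ and put $r=r_a$. By homogeneity we may assume that $|\xi_a|=1$, so that
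\begin{equation}\label{eq:dom}
|\xi_b|\le(r_b/r)^\nu\qquad\text{for every edge }b.
\end{equation}
Let $y,y'$ be nuclei at distance $r$ in the two fragments joined by $a$. Since $C_0$ is chosen after $C_2$, we may assume that $n\nu^2/r$ is as small as we wish.

\subsubsection*{\bf Step 1. A cube on which $|\Psi|$ is almost constant}
Tile $\R^{3N}$ by cubes $Q$ of side $s=r^{-5}$. The cubes with $\int_Q|\nabla\Psi|^2>r^5\int_Q|\Psi|^2$ carry a total mass at most $n^3r^{-5}\le r^{-4}/2$. At most $r^{19n}$ cubes meet the set $\cA$ of Lemma~\ref{lem:force}. So one cube $Q$ meeting $\cA$ satisfies
\[
\int_Q|\Psi|^2\ge r^{-24n},\qquad\int_Q|\nabla\Psi|^2\le r^5\int_Q|\Psi|^2.
\]
By Poincar\'e's inequality on $Q$, whose constant $(s/\pi)^2$ does not depend on the dimension, the variance of $|\Psi|$ on $Q$ is at most $r^{-5}$ times the mean of $|\Psi|^2$. Hence
\begin{equation}\label{eq:flat}
|\Psi|^2\ge\frac{r^{-24n}}{4|Q|}\quad\text{on at least three quarters of }Q.
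\end{equation}
The concentric cube $2Q$ is contained in $\Omega$.

\subsubsection*{\bf Step 2. The force is close to a polynomial which is not too small}
Let $P$ be the Taylor polynomial of degree $\nu$ of $\cF_\xi$ at the center of $Q$, and let $\mathfrak m=\max_Q|P|$.

At the center of $Q$, some electron $x_j$ is within $2r^4$ of $y$. Since $|u_\xi(y)-u_\xi(y')|=1$, one of the nuclei $w_0\in\{y,y'\}$ satisfies $|u_\xi(w_0)-u_\xi(x_j)|\ge1/2$. As a function of $x_j$, and up to an additive constant, $\cF_\xi$ is a sum of dipole potentials. They are located at the particles $w$ of the other fragments and have moments $-z_w(u_\xi(w)-u_\xi(x_j))$. By Lemma~\ref{lem:force}(i) and the definition of $\cA$, Lemma~\ref{lem:dip} applies with $R=r^5$.

So some derivative of $P$ of order at most $4n$ has modulus at least $r^{-Cn}$ at the center. By Markov's inequality, applied in each variable, this derivative is at most $(2\nu^2/s)^{4n}\mathfrak m\le r^{24n}\mathfrak m$. Therefore
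\begin{equation}\label{eq:m}
\mathfrak m\ge r^{-C_1n},
\end{equation}
where $C_1$ does not depend on $C_2$.

Next, $\cF_\xi$ is linear in $\xi$, and the coefficient of $\xi_b$ only involves pairs of particles at distance at least $3r_b/4$. This coefficient extends holomorphically to the polydisc of radius $r_b/20$ about the center of $Q$, where it is bounded by $Cn^2$. Cauchy's estimates and~\eqref{eq:dom} give, on $2Q$,
\begin{equation}\label{eq:rem}
|\cF_\xi-P|+|\nabla(\cF_\xi-P)|\le Cn^3\nu\sum_b|\xi_b|\Big(\frac{20s}{r_b}\Big)^\nu\le r^{-5\nu}.
\end{equation}
If $C_2\ge C_1$, the right side is at most $\frac12(24n)^{-\nu}\mathfrak m$.

\subsubsection*{\bf Step 3. The test function}
The Remez inequality of Brudnyi and Ganzburg~\cite{BG} states that
\[
\max_Q|P|\le\Big(\frac{4D|Q|}{|S|}\Big)^\nu\sup_S|P|
\]
for a polynomial of degree $\nu$, a convex body $Q\subset\R^D$ and a measurable subset $S$. With $D=3N$, it shows that $|P|\ge(24n)^{-\nu}\mathfrak m$ on at least half of $Q$. Combining this with~\eqref{eq:flat} and~\eqref{eq:rem}, we obtain
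\[
\int_Q\cF_\xi^2|\Psi|^2\ge\frac1{64}(24n)^{-2\nu}r^{-24n}\,\mathfrak m^2.
\]

Let $0\le\omega_0\le1$ equal $1$ on $Q$ and vanish outside $2Q$, with $|\nabla\omega_0|\le2/s$. Let $\omega$ be the maximum of its images under permutations of the electrons. Then $f_0=\omega\cF_\xi$ is admissible, and $\int f_0\cF_\xi|\Psi|^2\ge\int_Q\cF_\xi^2|\Psi|^2$.

Chebyshev's bound on lines through the center gives $|P|\le4^\nu\mathfrak m$ on $2Q$. By Markov's inequality and~\eqref{eq:rem}, it follows that $|\nabla f_0|\le r^{11}4^\nu\mathfrak m$. We take $f=-\kappa f_0$ and optimize over $\kappa>0$. Using~\eqref{eq:m}, we find
\[
2\int f\cF_\xi|\Psi|^2+\int|\nabla f|^2|\Psi|^2\le-(48n)^{-4\nu}r^{-C_3n},
\]
where $C_3$ does not depend on $C_2$. We now fix an integer $C_2\ge\max(4,C_1,C_3)$.

On the other hand, \eqref{eq:hkin} and~\eqref{eq:dom} give
\[
|h_{\rm kin}(\xi)|\le Cn^7r^{-2\nu}\sup_{t\ge G}t^{2\nu}e^{-\beta t/3}\le r^{-2\nu}e^{-\beta G/6}
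\]
for $C_0$ large. Since $\beta G=cC_0n^3$, we also have $e^{-\beta G/6}<(48n)^{-4\nu}$ for $C_0$ large. This proves~\eqref{eq:resp}, and completes the proof of Theorem~\ref{thm:index}.\qed

\section{Proof of Theorem~\ref{thm:isomers}: isomers}

We take $n=|Z|$.

(i) A local minimum is an equilibrium of index zero. It has a single $G$-fragment by Theorem~\ref{thm:index}, which gives the upper bound. The lower bound is Lemma~\ref{lem:force}(i).

(ii) We fix $y_1=0$. By (i), all the local minima lie in the interior of the compact set
\[
\mathcal K=\big\{Y:\ y_1=0,\quad1/(4n^2)\le|y_m-y_l|\le2C_0n^6\ \text{ for }m\ne l\big\}.
\]
Near $Y^0\in\mathcal K$, use the distortion $x\mapsto x+\sum_m\theta_m(x)(y_m-y_m^0)$, where $\theta_m\in C_c^\infty$ equals $1$ near $y_m^0$ and vanishes near the other nuclei. As in Section~\ref{sec:move} and in~\cite{Hu}, it turns $H_N(Y)$ into an analytic family of closed sectorial forms with a fixed domain.

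The eigenvalue $E_N(Y^0)$ is isolated and has finite multiplicity. By analytic perturbation theory~\cite[Ch.~VII]{Ka}, $E_N(Y)$ is, near $Y^0$, the lowest eigenvalue of a Hermitian matrix $A(Y)$ with real analytic entries. Its graph is locally given by $\det(A(Y)-E)=0$ and $A(Y)-E\ge0$, so it is semianalytic. Since $\mathcal K$ is compact, the restriction of $E_N$ to $\mathcal K$ is definable in the o-minimal structure $\R_{\rm an}$ of globally subanalytic sets.

We use three standard facts about this structure~\cite{DM}. A set given by a first order formula in definable objects is definable. A definable set has finitely many connected components, each of which is connected by definable paths. A definable function of one variable is piecewise $C^1$.

The set of local minima is thus definable and has finitely many components. Along a definable path inside it, the energy is continuous and piecewise $C^1$, and has a local minimum at every point. So it is constant.

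(iii) By~\eqref{eq:kin} and~\eqref{eq:lip}, $E_N$ is Lipschitz with constant $Cn^6$ for the distance $\max_m|y_m-y_m'|$, within $1/(8n^2)$ of any local minimum. Translate the members of the family so that $y_1=0$. Any two of them are then at distance at least $c\delta n^{-6}$, since otherwise the segment joining them would stay below the prescribed level. They all lie in a ball of radius $C_0n^6$, and the bound follows by comparing volumes.\qed

\section{Proof of Theorem~\ref{thm:bind}: effective binding}

Again $n=|Z|$, and $\gamma$ is as in~\eqref{eq:A}. We write $e=\inf_YE_N(Y)$.

\subsection{Reduction to two bound subsystems}
The energy $e(\cdot)$ is subadditive, as one sees by placing subsystems far apart. So $\Sigma$ is also the minimum of $\sum_ie(A_i)$ over all partitions into two or more non-empty subsystems. Among the optimal partitions we choose one with the largest number of parts. Splitting any of its parts then strictly increases the energy.

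If one part is a single electron, then $\Sigma\ge\inf E_{N-1}\ge e+\gamma$ by Theorem~\ref{thm:ion}, and the bound in (i) holds. We may therefore assume that every part contains a nucleus.

Each part has a minimizing geometry, by the standard argument of~\cite{MS,Le1}. Indeed, its energy is continuous and blows up at collisions. If its nuclei split into two groups at distance $L$, the IMS localization formula bounds its energy from below by that of a splitting, up to $O(1/L)$. So minimizing sequences are compact modulo translations. The same argument shows that $e$ is attained once we know that $e<\Sigma$.

Choose two parts $A$ and $B$. Either both are neutral, or $A$ is positive and $B$ is negative. Each of them which has electrons satisfies~\eqref{eq:A} at its minimizing geometry. For a neutral or positive part this is Theorem~\ref{thm:ion}. For a negative part $B$, note that moving one electron from $B$ to $A$ does not lower the total energy of the partition. It lowers $e(A)$ by at least $\gamma$, so it raises $e(B)$ by at least $\gamma$.

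By Proposition~\ref{prop:index}, both geometries have diameter at most $C_0n^6$. This is trivial for a part without electrons, which is a single nucleus.

Let $D=C_4n^6$ with $C_4\ge4C_0$. Confine the electrons of each part to the ball of radius $D$ centered at one of its nuclei, and let $\Phi_A,\Phi_B$ be Dirichlet ground states. Cutting off the true ground states and using~\eqref{eq:ims} and Lemma~\ref{lem:decay}, we see that the confinement costs at most
\begin{equation}\label{eq:conf}
Cn^4e^{-\beta D/4}=Cn^4e^{-cC_4n^4}.
\end{equation}

\subsection{The attraction}
Place the centers of the two balls at $0$ and $Re_1$, with $R=4D$, and rotate the two parts by $U,V\in SO(3)$. Let $I$ be their Coulomb interaction. We denote by $\ps{\cdot}$ the expectation in $\Phi_A\otimes\Phi_B$, averaged over $U$ and $V$. Since the balls are disjoint, antisymmetrization does not affect any of the energies below.

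By Newton's theorem, $\ps I=q_Aq_B/R$, where $q_A,q_B$ are the net charges. In the charged case we gain at least $1/R$.

In the neutral case $\ps I=0$, and we use a correlated trial state in the spirit of~\cite{LT}. Let $d_A,d_B$ be the dipole moments of the two parts before rotation, as functions of the electronic positions, and let
\[
f=\frac{Ud_A\cdot Vd_B-3(e_1\cdot Ud_A)(e_1\cdot Vd_B)}{R^3}.
\]
The terms of the multipolar expansion of $I$ belong to different isotypic components of $L^2(SO(3)^2)$, and $f$ is one of them. With $a=\ps{|d_A|^2}$ and $b=\ps{|d_B|^2}$, this gives
\[
\ps{If}=\ps{f^2}=\frac{2ab}{3R^6},\qquad\ps{|\nabla f|^2}\le\frac{4n(a+b)}{R^6}.
\]
By~\eqref{eq:kin} and symmetry, $\|\nabla_1\Phi_A\|^2\le3n^2$. The uncertainty principle $3\le2\|d_A\Phi_A\|\,\|\nabla_1\Phi_A\|$ then yields $a\ge3/(4n^2)$, and likewise for $b$. Hence $\ps{|\nabla f|^2}\le16n^3\ps{f^2}$.

Take $\lambda=1/(32n^3)$. Both $\lambda|I|$ and $\lambda|f|$ are at most $1/2$. By~\eqref{eq:ims}, the averaged energy of $(1-\lambda f)\Phi_A\otimes\Phi_B$, counted from the sum of the two Dirichlet energies, is
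\[
\ps{(1-\lambda f)^2I}+\lambda^2\ps{|\nabla f|^2}\le-\lambda\ps{f^2}\le-cn^{-7}R^{-6}.
\]
The norm of this state is at most $2$. So for some orientation we gain at least $cC_4^{-6}n^{-43}$.

In both cases the gain is more than twice the total cost~\eqref{eq:conf} of the two confinements, if $C_4$ is a large enough constant. Subadditivity now gives $e\le\Sigma-cn^{-43}$, which is (i).

\subsection{Quantum nuclei}
By the HVZ theorem~\cite{RS}, the essential spectrum starts at the lowest sum of the energies of two clusters. Dropping the kinetic energy of the nuclei shows that this is at least $\Sigma$.

Let $Y$ minimize $E_N$, with ground state $\Psi$. We multiply $\Psi$ by the product of the Dirichlet ground states of the balls $B(y_m,s)$, one for each nucleus, with $s<1/(4n^2)$. These balls are disjoint by Theorem~\ref{thm:isomers}(i). So we may impose either statistics without changing the energy, and by Newton's theorem the mean nuclear repulsion is exactly $W(Y)$. By~\eqref{eq:lip}, the energy of this state is at most
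\[
e+4n^4s+\frac{\pi^2n}{2s^2\min_m\mu_m}.
\]
Take $s=c'n^{-47}$ with $c'$ small, and $\min_m\mu_m\ge Cn^{138}$ with $C$ large. The last two terms then add up to less than half of the gap in (i). Removing the center of mass does not change the bottom of the spectrum, and (ii) follows.\qed

\end{document}
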